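\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
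\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Mesoscopic eigenvalue statistics for correlated random matrices:\\ all scales and the whole spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem for linear eigenvalue statistics of correlated random matrices on every spectral window that shrinks to a point and contains a diverging number of eigenvalues. This range is optimal. The theorem covers the bulk, the edges, the cusps and the crossovers between them, and it needs only the hypotheses of the local law. In the bulk it extends a theorem of Erd\H{o}s and Lee from $N^{-1+\eps}<\eta<N^{-\eps}$ to $N^{-1}\ll\eta\ll1$. The main step is an averaged local law with no $N^{\eps}$ or logarithmic loss.
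\end{abstract}

{\scriptsize\noindent 2020 Mathematics Subject Classification: 60B20, 15B52, 60F05.\\
Keywords and phrases: Central limit theorem, matrix Dyson equation, optimal local law, method of characteristics.\par}

\section{Introduction}

Let $H$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) random matrix whose eigenvalue density is approximated by a deterministic function $\rho$. Given a compactly supported function $g$, an energy $E_0\in\supp\rho$ and a scale $\eta_0>0$, we study
\begin{equation}\label{eq:stat}
\Tr f(H),\qquad f(x)\coloneqq g\Big(\frac{x-E_0}{\eta_0}\Big).
\end{equation}
This statistic is \emph{mesoscopic} when its window shrinks but still holds many eigenvalues:
\begin{equation}\label{eq:meso}
\eta_0\to0,\qquad N\int_{E_0-\eta_0}^{E_0+\eta_0}\rho(x)\,\dd x\to\infty .
\end{equation}

Erd\H{o}s and Lee \cite{EL} proved a central limit theorem (CLT) for \eqref{eq:stat} when the entries of $H$ are correlated. They assume that $E_0$ is in the bulk, that $N^{-1+\eps}<\eta_0<N^{-\eps}$, that $g\in C^2_c$, and that the covariances have some structure beyond what the local law requires. Their limiting variance is $(2\beta\pi^2)^{-1}\|g\|_{\dot H^{1/2}}^2$, where
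\[
\|g\|_{\dot H^{1/2}}^2\coloneqq\iint_{\R^2}\frac{(g(x)-g(y))^2}{(x-y)^2}\,\dd x\,\dd y .
\]
Here we prove a CLT under the sole condition \eqref{eq:meso} on the window, for the matrices covered by the local law of Erd\H{o}s, Henheik and Riabov \cite{EHR}. Edges and cusps are included. We also allow rougher test functions, identify the mean, and obtain convergence of all moments.

The proof in \cite{EL} computes the variance from two-resolvent local laws \cite{EHR2} and operator traces. We use neither. In the spirit of the three-step strategy \cite{EY}, we replace part of $H$ by a Gaussian matrix with the same covariance, split off a GOE or GUE component, and follow Dyson Brownian motion along characteristics, as in \cite{HL,AH}. Let $m$ be the Stieltjes transform of $\rho$. The fluctuation at $z$ is generated during the last stretch of the flow, of length $\tau=\Im z/\Im m(z)$, while the Gaussian replacement is harmless for times up to $\tau^{1/2}$. There is room between these two times in every spectral regime.

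Two points need new arguments. First, all regimes must be treated together without losing logarithms. This is done by an inequality for characteristics that holds for an arbitrary initial density (Lemma \ref{lem:char}). Apart from H\"older continuity, the only fact about the shape of $\rho$ that enters the estimates is a doubling property. Second, if the number of eigenvalues in the window grows slowly, the factor $N^\eps$ in the local law is too large. The usual Cauchy estimate for the nonlinear term does not close either, because it requires information below the scale under consideration. We replace it by interpolation along a curve that only moves away from the real axis (Lemma \ref{lem:boot}). At the other end of the range, where $\eta_0\to0$ slowly, we compare with a fully Gaussian matrix and use the Poincar\'e inequality.

\subsection{Results}

Write $H=A+W$ with $A=\E H$. For labels $\alpha_i\in[N]^2$, let $\kappa(\alpha_1,\dots,\alpha_k)$ be the joint cumulant of $\sqrt NW_{\alpha_1},\dots,\sqrt NW_{\alpha_k}$. The following assumptions are those of \cite[Section 2.1]{EHR}.

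\begin{assumption}[Expectation and moments]\label{as:mom}
We have $\|A\|\le C$, and $\E|\sqrt NW_\alpha|^p\le C_p$ for all $\alpha$ and $p$.
\end{assumption}

\begin{assumption}[Correlation structure]\label{as:cor}\leavevmode
\begin{enumerate}
\item[(i)] For each $k\ge2$, the $N^2\times N^2$ matrix with $(\alpha_1,\alpha_2)$ entry $\sum_{\alpha_3,\dots,\alpha_k}|\kappa(\alpha_1,\dots,\alpha_k)|$ has operator norm at most $C_k$.
\item[(ii)] The second cumulant splits as $\kappa_c+\kappa_d$ in such a way that, for every unit vector $\mathbf x$, the matrices with $(i,j)$ entries $\|\sum_ax_a\kappa_c(ai,j\,\cdot)\|$ and $\|\sum_ax_a\kappa_d(ai,\cdot\,j)\|$ have operator norm at most $C$. The inner norm is the Euclidean norm in the dotted index.
\item[(iii)] If $\|X\|,\|Y\|\le1$ and $\|Z\|_\hs\le1$, then
\[
N^{-3/2}\sum|\kappa(a_1b_1,a_2b_2,a_3b_3)|\,|X_{b_1a_2}|\,|Y_{b_2a_3}|\,|Z_{b_3a_1}|\le C .
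\]
\item[(iv)] For some $\mu\in(0,1/4]$ there is a graph on $[N]^2$ with degrees at most $N^{1/2-\mu}$ such that two families of entries are independent whenever their sets of labels are disjoint and not joined by an edge.\footnote{In \cite{EHR,EL} this condition is phrased entry by entry. We read it as joint independence, which is what a cumulant expansion uses.}
\end{enumerate}
For $\beta=2$, (i)--(iii) are required for every choice of real or imaginary part in each argument.
\end{assumption}

\begin{assumption}[Fullness]\label{as:full}
We have $N\,\E(\Tr WX)^2\ge c_{\rm full}\Tr X^2$ for all deterministic $X$ in the symmetry class of $H$.
\end{assumption}

These hypotheses follow from those of \cite{EL}. We do not need the summability along diagonals or the relation between $\kappa_c$ and $\kappa_d$ imposed in \cite[Assumption 1.3(ii)]{EL}. For $\beta=2$, we do not need the real and imaginary parts to be independent or identically distributed.

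Let $\cS[X]\coloneqq\E[WXW]$, and let $M(z)$ be the solution of the matrix Dyson equation (MDE)
\begin{equation}\label{eq:MDE}
-M(z)^{-1}=z-A+\cS[M(z)],\qquad \Im z\cdot\Im M(z)>0 .
\end{equation}
The function $m\coloneqq\langle M\rangle$ is the Stieltjes transform of a probability density $\rho$. As in \cite{EHR}, we call $E_0$ \emph{admissible} if $\|M(z)\|\le C_M$ whenever $|\Re z-E_0|\le c_M$, with constants $c_M,C_M$ independent of $N$. Bulk energies, meaning those with $\rho(E_0)\ge\eps_0$ for a fixed $\eps_0>0$, are always admissible \cite[Propositions 2.3 and 3.5]{AEK}. Both $E_0$ and $\eta_0$ may depend on $N$.

Our test functions form the class $\mathcal T$ of real, compactly supported, absolutely continuous $g$ with
\[
\int_0^1\|g'(\cdot+h)-g'\|_{L^1}\,\frac{\dd h}{h}<\infty .
\]
It contains the compactly supported functions in $W^{1+\eps,1}$. For example, it contains $C_c^{1,\eps}$, tent functions, and functions with a singularity $|x|^\eps$.

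The limit law depends only on the local shape of $\rho$, which we encode by
\[
\fm_N(\zeta)\coloneqq\frac{m(E_0+\eta_0\zeta)-\Re m(E_0+\ii\eta_0)}{\Im m(E_0+\ii\eta_0)} .
\]
These maps preserve the upper half-plane $\HH$ and fix $\ii$. Hence every subsequence has a further subsequence converging locally uniformly to some $\fm$, which we call a \emph{profile}. For $\zeta,\xi\in\C\setminus\R$ put
\[
\fq(\zeta,\xi)\coloneqq\frac{\fm(\zeta)-\fm(\xi)}{\zeta-\xi},\qquad \fq(\zeta,\zeta)\coloneqq\fm'(\zeta).
\]
If $\fm\equiv\ii$ on $\HH$, we instead set $\fq\coloneqq1$ whenever both arguments lie in the same half-plane. Define
\begin{align}
\mathsf V(g)&\coloneqq\lim_{\eps\downarrow0}\frac1{\pi^2}\iint g'(x)g'(y)\log\bigg|\frac{\fq(x+\ii\eps,y-\ii\eps)}{\fq(x+\ii\eps,y+\ii\eps)}\bigg|\,\dd x\,\dd y,\label{eq:V}\\
\mathsf B(g)&\coloneqq-\lim_{\eps\downarrow0}\frac1{2\pi}\int g'(x)\arg\fq(x+\ii\eps,x+\ii\eps)\,\dd x,\label{eq:B}
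\end{align}
with a continuous branch of the argument. It is part of the theorem that $\fq$ has no zeros and that these limits exist. Let $\beta_*\coloneqq2/\beta-1$.

\begin{theorem}[Mesoscopic CLT on all scales]\label{thm:main}
Let Assumptions \ref{as:mom}--\ref{as:full} hold, let $E_0\in\supp\rho$ be admissible, and assume \eqref{eq:meso}. Pass to a subsequence along which $\fm_N\to\fm$. Then for every $g\in\mathcal T$,
\[
\Tr f(H)-N\int f(x)\rho(x)\,\dd x\ \longrightarrow\ \mathsf N\big(\beta_*\mathsf B(g),\ \beta^{-1}\mathsf V(g)\big)
\]
in distribution and with all moments. In particular, $\Tr f(H)-\E\Tr f(H)\to\mathsf N(0,\beta^{-1}\mathsf V(g))$.
\end{theorem}

No subsequence is needed in the three basic regimes.

\begin{corollary}\label{cor:main}
Let Assumptions \ref{as:mom}--\ref{as:full} hold and let $g\in\mathcal T$. In \textup{(b)} and \textup{(c)} assume also that $E_0$ is admissible and $g$ is Lipschitz. The conclusion of Theorem \ref{thm:main} holds in the following cases.
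\begin{enumerate}
\item[\textup{(a)}] \emph{Bulk.} If $\rho(E_0)\ge\eps_0$ and $N^{-1}\ll\eta_0\ll1$, then $\mathsf B(g)=0$ and $\mathsf V(g)=(2\pi^2)^{-1}\|g\|^2_{\dot H^{1/2}}$.
\item[\textup{(b)}] \emph{Edge.} Let $E_0$ be a left $(+)$ or right $(-)$ edge, and let $\Delta$ be the minimum of $1$ and the length of the adjacent gap. If $N^{-2/3}\Delta^{1/9}\ll\eta_0\ll\Delta$, then $\mathsf B(g)=g(0)/4$ and $\mathsf V(g)=(4\pi^2)^{-1}\|g(\pm x^2)\|^2_{\dot H^{1/2}}$.
\item[\textup{(c)}] \emph{Cusp.} If $E_0$ is a zero of $\rho$ in the interior of $\supp\rho$ and $N^{-3/4}\ll\eta_0\ll1$, then $\mathsf B(g)=g(0)/3$ and, with $h(u)\coloneqq g(u^3)$,
\[
\mathsf V(g)=\frac1{2\pi^2}\iint h'(u)h'(v)\sgn(uv)\log\frac{u^2+uv+v^2}{(u-v)^2}\,\dd u\,\dd v .
\]
\end{enumerate}
\end{corollary}

Part (a) contains the main theorem of \cite{EL}. Small gaps and small positive minima of $\rho$ give further profiles, which Theorem \ref{thm:main} covers as well. Our second result is the main input for the first. Let $G(z)\coloneqq(H-z)^{-1}$ and $\DD\coloneqq\{z:|\Re z-E_0|\le c_M/2,\ 0<\Im z\le1\}$.

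\begin{theorem}[Local law without loss]\label{thm:sharp}
Let Assumptions \ref{as:mom}--\ref{as:full} hold and let $E_0\in\supp\rho$ be admissible. For every $p\ge1$ there is a constant $C_p$ such that, for all $z\in\DD$,
\[
\E|\langle G(z)\rangle-m(z)|^p\le\frac{C_p}{(N\Im z)^p}.
\]
\end{theorem}

The first condition in \eqref{eq:meso} is necessary for a universal limit, since for $\eta_0\sim1$ the variance involves the fourth cumulant already for Wigner matrices \cite{LP}. The second is necessary too. Moreover, finiteness of the limiting variance is not a sufficient condition on $g$.

\begin{proposition}[Sharpness]\label{prop:opt}
Let Assumptions \ref{as:mom}--\ref{as:full} hold.
\begin{enumerate}
\item[\textup{(a)}] Let $E_0\in\supp\rho$ be admissible and $\eta_0\to0$, and suppose that $N\int_{E_0-\eta_0}^{E_0+\eta_0}\rho$ stays bounded. If $0\le g\in\mathcal T$, then $\Tr f(H)-\E\Tr f(H)$ has no nondegenerate Gaussian limit.
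\item[\textup{(b)}] In the setting of Corollary \ref{cor:main}\textup{(a)}, suppose that $H$ takes finitely many values for each $N$. Then there is $g\in C_c(\R)$ with $\|g\|_{\dot H^{1/2}}<\infty$ for which $\Tr f(H)-\E\Tr f(H)$ is not tight.
\end{enumerate}
\end{proposition}

\begin{remark}
We do not claim that $\mathcal T$ is optimal, and we do not decide whether the CLT holds for all $g\in H^{1/2+\eps}$. On the macroscopic scale this regularity suffices for Wigner matrices with smooth entry distribution and test functions supported in the bulk \cite{LS}.
\end{remark}

\subsection{Related works}

Mesoscopic CLTs in the bulk go back to Boutet de Monvel and Khorunzhy \cite{BK}. For $N^{-1+\eps}\le\eta_0\le N^{-\eps}$ they were proved for Wigner matrices by He and Knowles \cite{HK}, and for Wigner-type matrices in \cite{LLS,R1}. The edge formula originates with Basor and Widom \cite{BW} and was extended to deformed Wigner matrices in \cite{LSX}. Riabov \cite{R2} found the limit laws at and near cusps for Wigner-type matrices, again with polynomial gaps at both ends of the range. The formulas in Corollary \ref{cor:main}(b) and (c) agree with those of \cite{R2}. For dependent entries, the closest results are \cite{EL} and the theorem of Kr\"uger and Nemish \cite{KN} on a fixed block structure, both in the bulk.

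The polynomial gaps have been removed for $\beta$-ensembles by Lambert \cite{Lam} and Peilen \cite{Pei}. Lee \cite{Lee} treats $(\log N)^{-1}\ll\eta_0\ll1$ for random regular graphs. Bounds of the type of Theorem \ref{thm:sharp} are due to Cacciapuoti, Maltsev and Schlein \cite{CMS} for Wigner matrices, and to Bourgade, Mody and Pain \cite{BMP} for $\beta$-ensembles; see also \cite{BH}. We know of no earlier bound of this type for correlated matrices.

Mesoscopic CLTs for Dyson Brownian motion were obtained in \cite{DJ,HL,AH}, and our martingale representation follows \cite{HL,AH}. The use of fullness to extract a GOE or GUE component from a correlated matrix is taken from \cite{EKS,EHR}.

\subsection{Organization}

Section \ref{sec:main} derives all results from Propositions \ref{prop:comp} and \ref{prop:gauss}. Section \ref{sec:prelim} collects the tools. The two propositions are proved in Sections \ref{sec:comp} and \ref{sec:gauss}.

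\subsection{Notation}

We write $\langle X\rangle=N^{-1}\Tr X$, $\|X\|_F^2=\Tr X^*X$ and $\|X\|_\hs^2=\langle X^*X\rangle$. The $L^p$ norm of a random variable is $\|\cdot\|_p$. Constants in $\lesssim$ and $\sim$ depend on the constants in the assumptions and on fixed parameters such as $p$. The relation $X\prec Y$ means that $\prob(|X|>N^\eps Y)\le N^{-D}$ for all $\eps,D>0$ and large $N$. We apply it only to variables with polynomially bounded moments, so it passes to moments.

The \emph{base interval} is $[E_0-c,E_0+c]$ with $c_M/2<c<c_M$. We shorten it slightly a finite number of times without comment. For $z\in\HH$ put
\[
\nu(z)\coloneqq N\Im z\,\Im m(z),\qquad\tau(z)\coloneqq\frac{\Im z}{\Im m(z)},\qquad d(z)\coloneqq\dist(z,\supp\rho),
\]
and $Y(z)\coloneqq\Tr G(z)-Nm(z)$. Condition \eqref{eq:meso} implies $\nu(E_0+\ii\eta_0)\to\infty$. Throughout, $\delta\coloneqq\mu/10$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

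Let $W^{\rm G}$ be a centered Gaussian matrix, independent of $W$ and with the same covariance. Set
\[
H^\theta\coloneqq A+\sqrt{1-\theta}\,W+\sqrt\theta\,W^{\rm G},\qquad\theta\in[0,1].
\]
These matrices satisfy our assumptions uniformly in $\theta$, and they share the same $M$. Let $Y^\theta$ be the function $Y$ for $H^\theta$.

\begin{proposition}[Comparison]\label{prop:comp}
Let $z_1,\dots,z_r\in\DD$ satisfy $\nu(z_j)\ge1$, and put $X^\theta\coloneqq(\Im z_j\,Y^\theta(z_j))_{j\le r}$. Let $P$ be a fixed polynomial of degree $p$ in $X^\theta$ and its conjugate. Uniformly in $\theta\in(0,1)$,
\begin{equation}\label{eq:compS}
|\partial_\theta\E P|\prec\max_j\tau(z_j)^{-1/2}.
\end{equation}
If $\Im z_j\ge N^{-2\delta}$ for all $j$, then also
\begin{equation}\label{eq:compL}
|\partial_\theta\E P|\lesssim\max_j(\Im z_j)^{1/3}\,\E(1+|X^\theta|)^p+N^{-\delta}.
\end{equation}
\end{proposition}

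\begin{proposition}[Matrices with a Gaussian component]\label{prop:gauss}
There is a constant $n_*\ge1$ with the following property. Let $z\in\DD$ satisfy $\nu(z)\ge n_*$, and assume one of
\[
\textup{(S)}\quad\tau(z)\lesssim N^{-\delta/2},\ \ \theta\sim\tau(z)^{3/4};\qquad\qquad\textup{(L)}\quad\Im z\gtrsim N^{-2\delta},\ \ \theta=1 .
\]
\begin{enumerate}
\item[\textup{(a)}] We have $\|\Im z\,Y^\theta(z)\|_p\le C_p$ for every $p$.
\item[\textup{(b)}] Suppose that $z=E_0+\ii\eta_0$, in the setting of Theorem \ref{thm:main}. Then $\fq$ has no zeros. The joint moments of $\cY^\theta_N(\zeta)\coloneqq\eta_0Y^\theta(E_0+\eta_0\zeta)$, at any finitely many points of $\C\setminus\R$, converge to those of a Gaussian field with $\cY(\bar\zeta)=\overline{\cY(\zeta)}$, whose mean and bilinear covariance are
\begin{equation}\label{eq:field}
\E\cY(\zeta)=\frac{\beta_*}2\frac{\dd}{\dd\zeta}\log\fq(\zeta,\zeta),\qquad\Cov(\cY(\zeta),\cY(\xi))=\frac2\beta\,\partial_\zeta\partial_\xi\log\fq(\zeta,\xi).
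\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If $\nu(z)<n_*$, then \eqref{eq:monoY} below reduces the claim to the point above $z$ at which $\nu=n_*$. So assume $\nu(z)\ge n_*$, and take $P=|X^\theta|^{2p}$ with $r=1$ and $p$ an integer.

If $d(z)\le N^{-\delta}$, then $\tau(z)\lesssim N^{-\delta/2}$ by Lemma \ref{lem:double}. Proposition \ref{prop:gauss}(a) bounds $\E P$ at $\theta=\tau(z)^{3/4}$. By \eqref{eq:compS}, this value differs from the one at $\theta=0$ by $O_\prec(\tau(z)^{1/4})=o(1)$.

If $\Im z\ge N^{-2\delta}$, then $\E P$ is bounded at $\theta=1$. By \eqref{eq:compL} and Gronwall's inequality it is bounded uniformly in $\theta\in[0,1]$.

In the remaining case $\Im z/d(z)\le N^{-\delta}$, and Theorem \ref{thm:EHR} gives $\Im z\,|Y(z)|\prec N^{-\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that the joint moments of $\cY_N\coloneqq\cY_N^0$ converge to those of $\cY$. For fixed $\zeta\in\HH$, the values of $\nu$ and $\tau$ at $E_0+\eta_0\zeta$ and at $E_0+\ii\eta_0$ are comparable by \eqref{eq:harnack}. Along a subsequence with $\eta_0\le N^{-\delta}$, we use case (S) of Proposition \ref{prop:gauss}(b) and \eqref{eq:compS}, with error $O_\prec(\tau^{1/4})=o(1)$. Along a subsequence with $\eta_0>N^{-\delta}$, we use case (L) and \eqref{eq:compL}. The moments are bounded uniformly in $\theta$ by the preceding proof, so the error is $O(\eta_0^{1/3}+N^{-\delta})=o(1)$.

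Let $\chi$ be a smooth even cutoff, equal to $1$ near $0$ and supported in $[-1,1]$. We use the extension from \cite{HK},
\[
\tilde g(x+\ii y)\coloneqq\chi(y)\big[g(x)+\ii(g(x+y)-g(x))\big].
\]
Where $\chi=1$ we have $\bar\partial\tilde g=\frac{\ii-1}2(g'(x+y)-g'(x))$. Hence $\bar\partial\tilde g(\zeta)/\Im\zeta$ is integrable for $g\in\mathcal T$. The Helffer--Sj\"ostrand formula extends to $\mathcal T$ by mollification and gives
\begin{equation}\label{eq:HS}
\Tr f(H)-N\int f\rho=\frac1\pi\int_\C\bar\partial\tilde g(\zeta)\,\cY_N(\zeta)\,\dd^2\zeta .
\end{equation}
By Theorem \ref{thm:sharp}, $\|\cY_N(\zeta)\|_p\lesssim|\Im\zeta|^{-1}$ on $\supp\tilde g$. Dominated convergence and Wick's formula show that the moments of \eqref{eq:HS} converge to those of a Gaussian. Its mean and variance are the integrals of \eqref{eq:field} against $\pi^{-1}\bar\partial\tilde g$ in each variable.

In these integrals, replace each variable $\zeta$ by $\zeta_\eps\coloneqq\zeta+\ii\eps\sgn\Im\zeta$. By dominated convergence, the original integrals are recovered as $\eps\downarrow0$. For $h$ holomorphic on $\C\setminus\R$, Stokes' formula gives
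\[
\frac1\pi\int\bar\partial\tilde g(\zeta)\,h(\zeta_\eps)\,\dd^2\zeta=\frac1{2\pi\ii}\int g(x)\big[h(x+\ii\eps)-h(x-\ii\eps)\big]\dd x .
\]
Apply this in each variable and integrate by parts. The mean becomes $\beta_*\mathsf B(g)$ and the variance becomes $\beta^{-1}\mathsf V(g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Lemma \ref{lem:AEK}, condition \eqref{eq:meso} holds in each case. The suitably normalized functions $\rho(E_0+\eta_0x)$ converge to $1$, to $(\pm x)_+^{1/2}$ and to $|x|^{1/3}$, respectively. By \eqref{eq:double}, the region $|x|>R$ contributes $O(R^{-1/2})$ to the Poisson integral that gives $\Im\fm_N$. So $\fm\equiv\ii$ in (a). Up to a real affine map, $\fm(\zeta)$ equals $\ii\zeta^{1/2}$ at a left edge, $\zeta^{1/2}$ at a right edge, and $e^{\ii\pi/3}\zeta^{1/3}$ at a cusp.

In (a) the kernel in \eqref{eq:V} is $-\log|x-y+2\ii\eps|$ plus a constant. Plancherel's theorem and monotone convergence give the claim.

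In (b) and (c), $\fm'$ is a multiple of $\zeta^{\gamma-1}$ with $\gamma=1/2$ or $1/3$, so $\mathsf B(g)=(1-\gamma)g(0)/2$. Since $\zeta$ is a polynomial in $\fm(\zeta)$, the kernel in \eqref{eq:V} is $O(1+|\log|x-y||)$ on compact sets. We may therefore let $\eps\downarrow0$ under the integral:
\[
\mathsf V(g)=\frac1{\pi^2}\iint g'(x)g'(y)\log\bigg|\frac{\fm(x)-\overline{\fm(y)}}{\fm(x)-\fm(y)}\bigg|\,\dd x\,\dd y .
\]
At an edge the kernel vanishes unless $x=\pm u^2$ and $y=\pm v^2$ with $u,v>0$, where it equals $\log\frac{u+v}{|u-v|}$. At a cusp $\fm(u^3)=(u+\ii\sqrt3|u|)/2$. These substitutions give the stated formulas.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:opt}]
(a) By \eqref{eq:HS}, Theorem \ref{thm:sharp} and \eqref{eq:double}, $\E\Tr f(H)$ is bounded. Since $\Tr f(H)\ge0$, every limit law of the centered statistic is supported on a half-line.

(b) Let $S_N(g)$ be the centered statistic. Let $\mathcal X$ be the Banach space of continuous functions supported in $[-1,1]$, with norm $\|g\|_\infty+\|g\|_{\dot H^{1/2}}$. Suppose that $S_N(g)$ is tight for all $g\in\mathcal X$. The closed sets $\{g:\sup_N\prob(|S_N(g)|>k)\le1/4\}$, $k\in\mathbb N$, then cover $\mathcal X$. By Baire's theorem there is $C$ such that $\prob(|S_N(g)|>C)\le1/2$ for all $N$ and all $\|g\|_{\mathcal X}\le2$.

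Let $h\in C_c^\infty(-1,1)$ with $|h|\le1$. For each $N$, the set of possible rescaled eigenvalues is finite. Truncated logarithms provide continuous bumps of height one with arbitrarily small support and $\dot H^{1/2}$ norm. So $h$ agrees on this finite set with some $g$ satisfying $\|g\|_{\mathcal X}\le2$, and therefore $\prob(|S_N(h)|>C)\le1/2$ for all $N$. This contradicts Corollary \ref{cor:main}(a) when $\|h\|_{\dot H^{1/2}}$ is large.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

If $h:\HH\to\HH$ is holomorphic and $|w-z|\le\Im z/2$, the Schwarz--Pick lemma gives
\begin{equation}\label{eq:harnack}
\Im h(w)\sim\Im h(z),\qquad|h(w)-h(z)|\lesssim\Im h(z),\qquad|x-h(w)|\sim|x-h(z)|\quad(x\in\R).
\end{equation}
If $h$ is the Stieltjes transform of a positive measure, then $y\Im h(E+\ii y)$ increases with $y$, and $|h'|\le\Im h/y$. For $z=E+\ii\eta$ and $z_1=E+\ii\eta_1$ with $\eta\le\eta_1$, integration gives
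\begin{equation}\label{eq:mono}
\eta\,|h(z)-h(z_1)|\le\eta_1\Im h(z_1).
\end{equation}
Applied to $\Tr G$ and $Nm$, this yields
\begin{equation}\label{eq:monoY}
\eta\,|Y(z)|\le2\eta_1|Y(z_1)|+2\nu(z_1).
\end{equation}

Our assumptions imply that $\cS$ is \emph{flat}, that is, $\cS[X]\sim\langle X\rangle$ for $X\ge0$. In the rest of this section, spectral parameters have real part in the base interval and $0<\Im z\le20$.

\begin{lemma}[{\cite[Propositions 2.1, 2.4, 3.5, 4.7, 10.1, Theorem 7.1 and Remark 7.3]{AEK}}]\label{lem:AEK}
Let $\|A\|\lesssim1$, let $\cS$ be self-adjoint and flat, and let $E_0\in\R$ be admissible with $|E_0|\lesssim1$.
\begin{enumerate}
\item[\textup{(a)}] $M$ is the Stieltjes transform of a positive matrix-valued measure of total mass $I$, carried by $\supp\rho$. It is $1/3$-H\"older continuous in operator norm, with bounded H\"older constant. Moreover $\|M^{-1}\|\lesssim1$ and $\|\Im M\|\lesssim\Im m$.
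\item[\textup{(b)}] There is $c\sim1$ such that, within distance $c$ of any point of $\supp\rho$ in the base interval, $\rho(u)$ is comparable to one of
\[
a+|u-u_0|^{1/3},\qquad\varkappa^{1/2}(\Delta+\varkappa)^{-1/6}.
\]
Here $a\ge0$ and $u_0\in\R$. In the second case, $\varkappa$ is the distance from $u$ to a gap of $\supp\rho$, and $\Delta$ is the minimum of $1$ and the length of that gap. Uniformly in $N$, we have $\rho(u)=h\Delta^{-1/6}\varkappa^{1/2}(1+o(1))$ as $\varkappa/\Delta\to0$ at an edge, and $\rho(u)=h|u-u_0|^{1/3}(1+o(1))$ as $u\to u_0$ at a cusp, with constants $h\sim1$.
\item[\textup{(c)}] There is $t_*\sim1$ with the following property. If $\cS'$ is self-adjoint and flat, and $\|\cS'[X]-\cS[X]\|\le t_*\|X\|$ for all $X$, then the solution of the MDE for $(A,\cS')$ is also $O(1)$ over the base interval.
\end{enumerate}
\end{lemma}

Let $x\in\supp\rho$ lie in the base interval, and put $\varrho_x(r)\coloneqq\int_{x-r}^{x+r}\rho$. By part (b), for $r\lesssim1$ the average $\varrho_x(r)/r$ is comparable to $a+(|x-u_0|+r)^{1/3}$ or to $(\varkappa+r)^{1/2}(\Delta+\varkappa+r)^{-1/6}$, with $\varkappa$ evaluated at $x$. Hence $\varrho_x(1)\sim1$ and
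\begin{equation}\label{eq:double}
\frac Rr\lesssim\frac{\varrho_x(R)}{\varrho_x(r)}\lesssim\Big(\frac Rr\Big)^{3/2},\qquad0<r\le R\lesssim1 .
\end{equation}
The upper bound remains true for all larger $R$. The \emph{fluctuation scale} $\eta_{\mathfrak f}(x)$ is defined by $\varrho_x(\eta_{\mathfrak f})=1/N$, so $\eta_{\mathfrak f}\lesssim N^{-2/3}$. Outside $\supp\rho$ it is defined to be comparable to its value at the nearest edge \cite[Definition 2.7]{EHR}.

\begin{lemma}\label{lem:double}
In the setting of Lemma \ref{lem:AEK},
\[
\int\frac{\rho(u)\,\dd u}{|u-z|^4}\sim\frac1{\tau(z)d(z)^2},\qquad\Im z\lesssim\tau(z)\lesssim d(z)^{1/2},\qquad\nu(z)\lesssim\Big(1+\frac{d(z)}{\eta_{\mathfrak f}(\Re z)}\Big)^{3/2}.
\]
Moreover, $\Im m(E+\ii y)\lesssim\Im m(E+\ii y')$ for $y\le y'\le20$.
\end{lemma}

\begin{proof}
Note that $1/\tau(z)=\int\rho(u)|u-z|^{-2}\dd u$. All claims are immediate if $\dist(\Re z,\supp\rho)\gtrsim1$. Otherwise the point $x\in\supp\rho$ nearest to $z$ lies in the base interval, and $|u-z|\sim|u-x|+d$ on $\supp\rho$, where $d=d(z)$. A dyadic decomposition and \eqref{eq:double} give
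\[
\int\rho(u)|u-z|^{-k}\,\dd u\sim d^{-k}\varrho_x(d),\qquad k=2,4 .
\]
The displayed claims follow from this, together with $\varrho_x(d)\gtrsim d^{3/2}$, $\Im m\lesssim1$ and $\nu(z)\lesssim N\varrho_x(d)$. Finally, $\Im m(E+\ii y)\sim(y/d)\cdot\varrho_x(d)/d$, and both factors increase with $y$ up to constants.
\end{proof}

\begin{theorem}[Local law, {\cite[Theorem 2.8]{EHR}}]\label{thm:EHR}
Let Assumptions \ref{as:mom}--\ref{as:full} hold, let $E_0$ be admissible, and fix $\eps>0$. Uniformly for $d(z)\ge N^\eps\eta_{\mathfrak f}(\Re z)$, deterministic unit vectors $\mathbf x,\mathbf y$ and deterministic matrices $X$,
\[
|\mathbf x^*(G-M)(z)\,\mathbf y|\prec(N\tau(z))^{-1/2},\qquad|\Tr X(G-M)(z)|\prec\frac{\|X\|_\hs}{d(z)} .
\]
\end{theorem}

By a grid argument these bounds hold simultaneously in $z$, as long as $\Im z\ge N^{-2}$. By Lemma \ref{lem:double}, they apply whenever $\nu(z)\ge N^\eps$ for some fixed $\eps>0$.

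\begin{corollary}\label{cor:ext}
If $\nu(z)\gtrsim1$, then $\max_{a,b}|(G-M)_{ab}(z)|\prec(N\tau(z))^{-1/2}\lesssim1$ and $\Im z\,|Y(z)|\prec1$.
\end{corollary}

\begin{proof}
We have $N\tau=\nu/(\Im m)^2\gtrsim1$. Fix a small $\eps>0$. It remains to treat $\nu(z)<N^\eps$. Let $z_1$ be the point above $z$ with $\nu(z_1)=N^\eps$. By \eqref{eq:monoY}, $\Im z\,|Y(z)|\prec N^\eps$. For a unit vector $\mathbf x$, the quantities $\Im\mathbf x^*G\mathbf x$, $\Im\mathbf x^*M\mathbf x$ and $\mathbf x^*(G-M)\mathbf x$ at $z_1$ are all $O_\prec(\Im m(z_1))$. Then \eqref{eq:mono} gives
\[
|\mathbf x^*(G-M)(z)\,\mathbf x|\prec\frac{N^\eps}{N\Im z}\lesssim N^\eps(N\tau(z))^{-1/2}.
\]
Polarize, and recall that $\eps$ is arbitrary.
\end{proof}

The next lemma is a version of the multivariate cumulant expansion of \cite{EKS,EHR}. We include a proof for dependency graphs. Let $\cN(I)$ be the set of labels equal or adjacent to a label in $I$. Enlarging the degrees by a constant factor, we may assume that these sets are invariant under $ab\mapsto ba$. Write $W|_\cN$ for $W$ with the entries outside $\cN$ set to zero.

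\begin{lemma}\label{lem:cum}
Let $F$ be holomorphic in the matrix entries near the Hermitian matrices, with derivatives of polynomial growth. It may depend on further randomness independent of $W$. For every $L\ge2$,
\[
\E W_\alpha F(W)=\sum_{k=1}^{L-1}\sum_{|\ba|=k}\frac{\kappa(\alpha,\ba)}{k!\,N^{(k+1)/2}}\,\E\,\partial_{\ba}F(W)+O\Big(N^{-\mu L}\sup\big\|\partial_{\ba}F(W-\lambda W|_\cN)\big\|_2\Big).
\]
The supremum is over tuples $\ba$ of length $L$, over $\lambda\in[0,1]$, and over transposition invariant sets with $|\cN|\le C_LN^{1/2-\mu}$.
\end{lemma}

\begin{proof}
For tuples of labels $I,J$ with $|J|<L$, put $W_I\coloneqq\prod_{\gamma\in I}W_\gamma$ and $a(I,J)\coloneqq\E W_I\partial_JF(W)$. The variable $\partial_JF(W-W|_{\cN(I)})$ is independent of $W_I$, so their covariance vanishes. Taylor expanding the former around $W$ gives
\[
a(I,J)=\E W_I\,\E\partial_JF-\sum_{k=1}^{L-|J|-1}\frac{(-1)^k}{k!}\sum_{K\in\cN(I)^k}\big[a(IK,JK)-\E W_I\;a(K,JK)\big]+\text{remainder},
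\]
where the remainder involves only derivatives of order $L$. Start from $(I,J)=(\alpha,\emptyset)$ and iterate; the iteration stops after at most $L$ steps. Each new derivative comes with one new entry of $W$, of size $N^{-1/2}$, and with a sum over $O(N^{1/2-\mu})$ labels. We obtain $\sum_{|J|<L}c_J\E\partial_JF$ plus an error of the stated size, where the coefficients $c_J$ do not depend on $F$.

For polynomials of degree less than $L$ the error vanishes, and the claimed identity is the moment--cumulant relation. The functionals $F\mapsto\E\partial_JF$, with $J$ unordered, are linearly independent on these polynomials. This identifies the coefficients.
\end{proof}

\section{Proof of Proposition \ref{prop:comp}}\label{sec:comp}

In this section $G$ is the resolvent of $H^\theta$. We view $P$ as a holomorphic function of the entries, writing conjugates as resolvents at $\bar z_j$. For $\alpha_i=a_ib_i$, the resolvent expansion gives
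\begin{equation}\label{eq:der}
\partial_{\alpha_1}\cdots\partial_{\alpha_k}\big(\eta\Tr G(z)\big)=\frac{(-1)^k}k\,\eta\,\partial_z\sum_{\pi\in S_k}\prod_{i=1}^kG_{b_{\pi(i)}a_{\pi(i+1)}}(z),\qquad\eta=|\Im z|,
\end{equation}
where $\pi(k+1)=\pi(1)$. By Cauchy's formula, $\eta\partial_z$ is an average with bounded weights over a circle of radius $c\eta$ around $z$. On this circle, $\nu$ and $\tau$ are comparable to their values at $z$. Corollary \ref{cor:ext} therefore shows that $X^\theta$ and all derivatives of $P$ are $O_\prec(1)$.

The same is true after $W$ is replaced by $W-\lambda W|_\cN$ as in Lemma \ref{lem:cum}. Indeed, $\sum_{\alpha\in\cN}|W_\alpha|\prec N^{-\mu}$. By the resolvent identity, the entries of $G$ remain $O_\prec(1)$, and then by \eqref{eq:der} so does $X^\theta$.

Differentiate $\E P$ in $\theta$. Apply Lemma \ref{lem:cum} to $W$, with $\mu L\ge4$, and Gaussian integration by parts to $W^{\rm G}$. The second cumulants cancel, which leaves
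\begin{equation}\label{eq:expand}
|\partial_\theta\E P|\lesssim\sum_{k=3}^LN^{-k/2}\Big|\sum_{|\ba|=k}\kappa(\ba)\,\E\,\partial_{\ba}P\Big|+N^{-1}.
\end{equation}
By the chain rule, $\partial_{\ba}P$ is a sum over partitions of $\ba$ into blocks. Each summand is a polynomial in $X^\theta$ of degree at most $p$, independent of the labels, times one factor \eqref{eq:der} for each block. In these factors we write every $G$ as $M+(G-M)$ and expand. Assumption \ref{as:cor}(i) gives
\begin{equation}\label{eq:l1}
\sum_{|\ba|=k}|\kappa(\ba)|\lesssim N^2 .
\end{equation}
Put $\eta_+\coloneqq\max_j\Im z_j$ and $\tau_-\coloneqq\min_j\tau(z_j)$.

\emph{Terms without $G-M$.} By H\"older continuity and Cauchy's formula, $\|\eta M'\|\lesssim\eta^{1/3}$, and every block contains such a factor. For $k\ge4$, \eqref{eq:l1} bounds the sum over labels, including the prefactor $N^{-k/2}$, by $C\eta_+^{1/3}$. For $k=3$ and a single block, Assumption \ref{as:cor}(iii) gives the same bound. Any other partition of three labels has a singleton block, say $\{\alpha_1\}$. Bounding the other blocks by a constant and using Assumption \ref{as:cor}(i), we get
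\[
N^{-3/2}\sum_{\alpha_1,\alpha_2,\alpha_3}|\kappa(\alpha_1,\alpha_2,\alpha_3)|\,|\eta M'_{b_1a_1}|\lesssim N^{-3/2}\cdot N\cdot\|\eta M'\|_F\lesssim\eta_+^{1/3}.
\]
So these terms contribute $O(\eta_+^{1/3}\E(1+|X^\theta|)^p)$ to \eqref{eq:expand}.

\emph{Terms with $\ell\ge1$ factors $G-M$.} By Corollary \ref{cor:ext} and \eqref{eq:l1}, they contribute
\begin{equation}\label{eq:crude}
O_\prec\big(N^{2-k/2}(N\tau_-)^{-\ell/2}\big).
\end{equation}
This is $O_\prec(\tau_-^{-1/2})$, which proves \eqref{eq:compS}.

Now let $\Im z_j\ge N^{-2\delta}$, so that $\tau_-\gtrsim N^{-2\delta}$. Then \eqref{eq:crude} is $O_\prec(N^{-1/2+2\delta})$ unless $k=3$ and $\ell=1$. In that case, the sum over labels is an average over $w$ of terms $N^{-3/2}\Tr Z(G-M)(w)$ with deterministic $Z=Z(w)$.

By \eqref{eq:l1}, $\sum_{a,b}|Z_{ab}|\lesssim N^2$. Fixing an entry of $Z$ fixes one index of one label. The other index of that label takes $N$ values. The two remaining labels take $O(N^{1-2\mu})$ values, because the cumulant vanishes unless the three labels form a connected set in the dependency graph. Hence $\max|Z_{ab}|\lesssim N^{2-2\mu}$, and so $\|Z\|_F\lesssim N^{2-\mu}$. Theorem \ref{thm:EHR} now gives
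\[
N^{-3/2}|\Tr Z(G-M)(w)|\prec N^{-2}\|Z\|_F\,N^{2\delta}\lesssim N^{-\mu+2\delta}.
\]
This proves \eqref{eq:compL}.\qed

\section{Proof of Proposition \ref{prop:gauss}}\label{sec:gauss}

\subsection{The flow}

Let $U_t$ be Brownian motion in the symmetry class of $H$, normalized by $\E(\Tr XU_t)^2=\frac{2t}{\beta N}\Tr X^2$. Then $\E U_1XU_1=\langle X\rangle+\beta_*X^{\mathsf T}/N$. In case (S) put $T\coloneqq c_{\rm full}\theta/4$. In case (L) let $T$ be any sufficiently small positive constant.

By fullness, the covariance of $U_T$ is at most half that of $\sqrt\theta\,W^{\rm G}$. So $H^\theta$ has the law of $H_T$, where
\[
H_t\coloneqq H_0+U_t
\]
and $H_0$ is independent of $U$. The matrix $H_0$ is the sum of $A+\sqrt{1-\theta}\,W$ and an independent Gaussian matrix, and it satisfies Assumptions \ref{as:mom}--\ref{as:full}. Its self-energy is $\cS_0[X]=\cS[X]-T\langle X\rangle-\beta_*TX^{\mathsf T}/N$. In case (L), $H_0$ is Gaussian.

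Let $M_t$ solve the MDE with self-energy $\cS_0+t\langle\cdot\rangle$, and let $m_t$ and $\rho_t$ be the associated Stieltjes transform and density. By Lemma \ref{lem:AEK}(c), Lemma \ref{lem:double} applies to $m_0$ and $m_T$, and Theorem \ref{thm:EHR} applies to $H_0$. For $\beta=1$ the functions $m_T$ and $m$ differ slightly.

\begin{lemma}\label{lem:transp}
If $z\in\DD$ and $\nu(z)\ge1$, then $|m_T(z)-m(z)|\lesssim T(N\Im z)^{-1}\Im m(z)$.
\end{lemma}

\begin{proof}
The matrix $M_T(z)$ solves \eqref{eq:MDE} with $z$ replaced by $z+D$, where $D\coloneqq-\beta_*TM_T(z)^{\mathsf T}/N$. Since $N\Im z\gtrsim1$ and $T$ is small, $\|D\|\le CT/N\le\Im z/2$. For $|v|<\Im z/\|D\|$, the matrix $z+vD$ has positive imaginary part. The MDE with this spectral parameter has a unique solution with positive imaginary part, and the solution is holomorphic in $v$ \cite{HRS}. Its normalized trace maps this disc into $\HH$ and takes the values $m(z)$ at $0$ and $m_T(z)$ at $1$. The Schwarz lemma gives the claim.
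\end{proof}

Define the characteristic ending at $z$ by
\[
\omega_t=\omega_t(z)\coloneqq z+(T-t)m_T(z),\qquad0\le t\le T .
\]
Uniqueness for the MDE gives $m_t(\omega_t(z))=m_T(z)$, which is Biane's subordination relation \cite{Bia}. For $z\in\HH$ put
\[
y_t\coloneqq\Im\omega_t,\qquad\tau_t\coloneqq\frac{y_t}{\Im m_T(z)}=\tau_T+T-t,\qquad\nu_t\coloneqq Ny_t\Im m_T(z).
\]
As functions of $t$, these three quantities are proportional. Also $Ny_t^2=\nu_t\tau_t$ and $1/\tau_t=\int\rho_t(x)|x-\omega_t|^{-2}\dd x$. For $a>0$ we have
\begin{equation}\label{eq:int}
\int_0^u\nu_t^{-a}\,\frac{\dd t}{\tau_t}\le\frac{\nu_u^{-a}}a .
\end{equation}
Since $|m_T(z)|^2\le1/\tau_0\le1/T$, characteristics have length at most $\sqrt T$. In particular, those ending over a slightly shorter base interval stay over the base interval.

Let $G_t$ be the resolvent of $H_t$, and put $Y_t\coloneqq\Tr G_t-Nm_t$. Primes denote derivatives in the spectral parameter. It\^o's formula gives
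\[
\dd Y_t(\omega_t)=\Big[\langle G_t\rangle'\,Y_t+\frac{\beta_*}2\langle G_t\rangle''\Big](\omega_t)\,\dd t-\Tr G_t(\omega_t)^2\,\dd U_t .
\]
Since $\partial_t\omega_t'=-m_t'(\omega_t)\,\omega_t'$, multiplication by $\omega_t'$ removes the term $m_t'Y_t$. Thus
\begin{equation}\label{eq:duhamel}
\omega_u'Y_u(\omega_u)=\omega_0'Y_0(\omega_0)+\frac{\beta_*}2\int_0^u\omega_t'\,m_t''(\omega_t)\,\dd t+\int_0^u\omega_t'\,\mathcal R_t\,\dd t+\cM_u(z),
\end{equation}
where
\[
\mathcal R_t\coloneqq\frac1N\Big[Y_tY_t'+\frac{\beta_*}2Y_t''\Big](\omega_t),\qquad\cM_u(z)\coloneqq-\int_0^u\omega_t'\Tr G_t(\omega_t)^2\,\dd U_t .
\]
By \eqref{eq:duhamel}, $\cM_u(z)$ is holomorphic in $z$. Its bracket is
\begin{equation}\label{eq:bracket}
\dd[\cM(z),\cM(w)]_t=\frac2\beta\,\omega_t'(z)\,\omega_t'(w)\,\big\langle G_t(\omega_t(z))^2G_t(\omega_t(w))^2\big\rangle\,\dd t .
\end{equation}

\subsection{Estimates on the characteristics}

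For $t\le u$ put
\[
J_{t,u}\coloneqq y_u\,\Big|\frac{\omega_t'}{\omega_u'}\Big|,\qquad Q_t\coloneqq\int\frac{\rho_t(x)\,\dd x}{|x-\omega_t|^4}.
\]
The next lemma uses no regularity of $\rho_t$.

\begin{lemma}\label{lem:char}
For $z\in\HH$ and $0\le t\le u\le T$ we have $\Re\omega_t'>0$ and
\[
J_{t,u}\le y_t,\qquad J_{t,u}^2Q_t\le\frac{2\tau_u}{\tau_t^2},\qquad J_{t,u}|m_t''(\omega_t)|\le\frac{3\tau_u^{1/2}}{\tau_t^{3/2}} .
\]
Moreover, $|\omega_t(z)-\omega_t(w)|\ge|z-w|/2$ for all $z,w\in\C\setminus\R$.
\end{lemma}

\begin{proof}
Put $s=u-t$ and $\lambda=\tau_u/\tau_t=y_u/y_t$. From $\omega_u=\omega_t-s\,m_t(\omega_t)$ we get $\omega_u'/\omega_t'=1-s\,m_t'(\omega_t)$. For real $x$,
\begin{equation}\label{eq:resq}
\Re\frac1{(x-\omega_t)^2}=\frac1{|x-\omega_t|^2}-\frac{2y_t^2}{|x-\omega_t|^4}.
\end{equation}
Integrating against $\rho_t$ gives
\[
\Re\frac{\omega_u'}{\omega_t'}=\lambda+2sy_t^2Q_t .
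\]
This proves $J_{t,u}\le y_t$, and taking $u=T$ proves $\Re\omega_t'>0$. By the inequality of arithmetic and geometric means,
\[
J_{t,u}^2Q_t\le\frac{\lambda^2y_t^2Q_t}{(\lambda+2sy_t^2Q_t)^2}\le\min\Big\{\frac1{\tau_t},\frac{\lambda}{8s}\Big\}.
\]
Use the first bound if $s\le\tau_u$, and the second if $s>\tau_u$, in which case $s\ge\tau_t/2$. This gives $J_{t,u}^2Q_t\le2\tau_u/\tau_t^2$. The bound on $m_t''$ follows from $|m_t''(\omega_t)|\le2(Q_t/\tau_t)^{1/2}$.

Finally, $z=\omega_t(z)-(T-t)m_t(\omega_t(z))$. By Cauchy--Schwarz and $\tau_t\ge T-t$, the difference quotient of $m_t$ between $\omega_t(z)$ and $\omega_t(w)$ has modulus at most $1/(T-t)$. This gives the last claim.
\end{proof}

Let $\Re z$ lie in the base interval and $\Im z\le10$, and put $d_0\coloneqq\dist(\omega_0,\supp\rho_0)$. Lemma \ref{lem:double} for $\rho_0$ gives $Q_0\gtrsim1/(\tau_0d_0^2)$. Combining this with Lemma \ref{lem:char}, we find that the initial condition is damped:
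\begin{equation}\label{eq:init}
J_{0,u}\,|Y_0(\omega_0)|\lesssim(\tau_u/\tau_0)^{1/2}\,d_0|Y_0(\omega_0)| .
\end{equation}

\subsection{A bootstrap in the number of eigenvalues}

Fix $z_*=E+\ii\eta_*\in\DD$ and put $\nu_*\coloneqq\nu_T(z_*)$. Assume that
\begin{equation}\label{eq:hyp}
\nu_*\ge n_*/2,\qquad\nu_0(z_*)\gtrsim N^{\delta/10}.
\end{equation}
This holds under the hypotheses of Proposition \ref{prop:gauss}, by Lemma \ref{lem:transp}. Indeed, in case (S) we have $\nu_0\ge\nu_TT/\tau_T\gtrsim N^{\delta/8}$, and in case (L) we have $\nu_0\ge\nu_T\gtrsim N\eta_*^2\gtrsim N^{1/2}$.

Let $\Gamma\coloneqq\{E+\ii y:\eta_*\le y\le10\}$. By Lemma \ref{lem:double} for $m_T$, every $z\in\Gamma$ satisfies
\begin{equation}\label{eq:growth}
\nu_T(z)\gtrsim\frac{\Im z}{\eta_*}\,\nu_*,\qquad\nu_0(z)\gtrsim N^{\delta/10}.
\end{equation}
By monotonicity, also $\nu_t(z)\ge\nu_*$. Define the stopping time
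\[
\sigma\coloneqq\inf\big\{t\in[0,T]:\ y_t|Y_t(\omega_t)|\ge\nu_t^{1/4}\text{ for some }z\in\Gamma\big\},\qquad\inf\emptyset=\infty .
\]

\begin{lemma}\label{lem:boot}
If $n_*$ is large enough and $T$ is small enough, then $\prob(\sigma\le T)\le C_p\nu_*^{-p}$ for every $p$. Moreover, for $z\in\Gamma$ with $\Im z\le1$, for $t<\sigma$ and for $t\le u\le T$,
\begin{gather}
y_t^{k+1}|Y_t^{(k)}(\omega_t)|\lesssim\nu_t^{1-\frac3{4(k+1)}}\qquad(0\le k\le3),\label{eq:interp}\\
J_{t,u}|\mathcal R_t|\lesssim\frac{\nu_t^{-1/8}}{\tau_t},\qquad J_{t,u}^2\langle|G_t(\omega_t)|^4\rangle\lesssim\frac{\tau_u}{\tau_t^2}+\frac{\nu_t^{-3/8}}{\tau_t}.\label{eq:errors}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: derivatives.} Let $t<\sigma$ and $z\in\Gamma$. Then $\Im\langle G_t(\omega_t)\rangle\le2\Im m_t(\omega_t)$. By \eqref{eq:harnack} applied to $\langle G_t\rangle$ and to $m_t$, the function
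\[
h(v)\coloneqq\frac{y_t}{\nu_t}\,Y_t(\omega_t+vy_t/2)
\]
is bounded by a constant on the unit disc. Thus Cauchy's formula gives
\begin{equation}\label{eq:trivial}
y_t^{k+1}|Y_t^{(k)}(\omega_t)|\lesssim\nu_t .
\end{equation}

Suppose now that $\Im z\le1$, so that $y_t\le2$. The curve $\omega_t(\Gamma)$ passes through $\omega_t(z)$ and reaches height $10$. In the variable $v$ it therefore joins $0$ to the unit circle. On this curve, $|h|\lesssim\varepsilon\coloneqq\nu_t^{-3/4}$ by the definition of $\sigma$ and \eqref{eq:harnack}.

Put $r\coloneqq\varepsilon^{1/(k+1)}$, which is small if $n_*$ is large. Choose points $v_0,\dots,v_k$ on the curve with $|v_j|=jr$. Their mutual distances are at least $r$, so the divided difference $h[v_0,\dots,v_k]$ is $O(\varepsilon r^{-k})=O(r)$. By Cauchy's formula and the boundedness of $h$, it differs from $h^{(k)}(0)/k!$ by $O(r)$. Hence $|h^{(k)}(0)|\lesssim r$, which is \eqref{eq:interp}.

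Using $J_{t,u}\le y_t$ and $Ny_t^2=\nu_t\tau_t$, we obtain
\[
J_{t,u}|\mathcal R_t|\lesssim\frac{\nu_t^{1/4}\nu_t^{5/8}+\nu_t^{3/4}}{\nu_t\tau_t}.
\]
By \eqref{eq:resq},
\[
\big|\langle|G_t(\omega_t)|^4\rangle-Q_t\big|\le\frac1{2Ny_t^2}\Big(\frac{|Y_t(\omega_t)|}{y_t}+|Y_t'(\omega_t)|\Big).
\]
Together with Lemma \ref{lem:char}, these two estimates give \eqref{eq:errors}.

If instead $\Im z>1$, then $\tau_t\ge1$ and $\nu_t\le2\nu_u$. In this case \eqref{eq:trivial} gives $J_{t,u}|\mathcal R_t|\lesssim\nu_u^{1/4}$ and $J_{t,u}^2\langle|G_t(\omega_t)|^4\rangle\lesssim1$. By \eqref{eq:int}, we conclude that for all $z\in\Gamma$ and $u\le T$,
\begin{equation}\label{eq:integrated}
\int_0^{u\wedge\sigma}J_{t,u}|\mathcal R_t|\,\dd t\lesssim1+T\nu_u^{1/4},\qquad\int_0^{u\wedge\sigma}J_{t,u}^2\langle|G_t(\omega_t)|^4\rangle\,\dd t\lesssim1 .
\end{equation}

\emph{Step 2: the martingale.} The discs $D_k\coloneqq\{|z-z_k|\le\Im z_k/4\}$, with centers $z_k\coloneqq E+\ii(5/4)^k\eta_*\in\Gamma$, cover $\Gamma$. Fix $k$, and for $j\ge0$ put $u_j\coloneqq T-(2^j-1)\tau_T(z_k)$. We consider only those $j$ with $u_j\ge0$.

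On the cell $[u_{j+1}\vee0,u_j]\times D_k$, the quantities $y_u$, $\nu_u$ and $|\omega_u'|$ are comparable to their values at $(u_j,z_k)$. In the variable $z$ this follows from \eqref{eq:harnack} applied to $\omega_u$, $m_T$ and $\ii\omega_u'$. In the variable $u$ it follows from $|\partial_u\log\omega_u'|\le1/\tau_u$.

By \eqref{eq:harnack}, the quadratic variation of $\cM(z)$ on the circle $|z-z_k|=\Im z_k/2$ is bounded by a constant times that of $\cM(z_k)$. The latter is controlled up to time $u_j\wedge\sigma$ by \eqref{eq:bracket} and \eqref{eq:integrated}. Cauchy's formula on this circle and the Burkholder--Davis--Gundy inequality give
\[
\Big\|\sup_{\text{cell}}\frac{y_u}{|\omega_u'|}\,|\cM_{u\wedge\sigma}(z)|\Big\|_p\le C_p .
\]
By \eqref{eq:growth}, $\nu_u\gtrsim2^j(5/4)^k\nu_*$ on the cell. Apply Markov's inequality and sum over $j$ and $k$. With probability at least $1-C_p\nu_*^{-p/4}$,
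\begin{equation}\label{eq:mart}
\frac{y_u}{|\omega_u'|}\,|\cM_{u\wedge\sigma}(z)|\le\frac14\nu_u^{1/4}\qquad\text{for all }u\le T,\ z\in\Gamma .
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eq:growth} and Theorem \ref{thm:EHR} for $H_0$, we have $d_0|Y_0(\omega_0)|\le N^{\delta/100}$ on all of $\Gamma$, except with probability $O(N^{-p})=O(\nu_*^{-p})$. Since $\tau_u/\tau_0=\nu_u/\nu_0\le1$, \eqref{eq:init} then gives
\[
J_{0,u}|Y_0(\omega_0)|\lesssim N^{\delta/100}\nu_0^{-1/4}\nu_u^{1/4}=o(\nu_u^{1/4}).
\]
Suppose that this bound and \eqref{eq:mart} hold, and that $\sigma\le T$. Multiply \eqref{eq:duhamel} at $u=\sigma$ by $y_u/|\omega_u'|$. The term with $m_t''$ is $O(1)$ by Lemma \ref{lem:char}. Using \eqref{eq:integrated}, we get
\[
y_\sigma|Y_\sigma(\omega_\sigma)|\le\big(\tfrac12+CT\big)\nu_\sigma^{1/4}+C<\nu_\sigma^{1/4}\qquad\text{for all }z\in\Gamma .
\]
By continuity and compactness of $\Gamma$, this contradicts the definition of $\sigma$.
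\end{proof}

We also need a bound on the event $\{\sigma\le T\}$. For $\nu_*\le\Lambda\le\nu_T(E+\ii)$, apply Lemma \ref{lem:boot} at the point above $z_*$ where $\nu_T=\Lambda$. This point satisfies \eqref{eq:hyp} by \eqref{eq:growth}. Then \eqref{eq:monoY} gives
\[
\prob\big(\eta_*|Y_T(z_*)|>C\Lambda\big)\le C_p\Lambda^{-p}.
\]
For larger $\Lambda$ the event is empty, because $\eta_*|Y_T|\le2N$ and $\nu_T(E+\ii)\sim N$. So $\|\eta_*Y_T(z_*)\|_p\lesssim\nu_*$. By H\"older's inequality, the event $\{\sigma\le T\}$ contributes $O(\nu_*^{-1})$ to this norm. On the complementary event we use \eqref{eq:duhamel}, \eqref{eq:init}, \eqref{eq:errors} and \eqref{eq:int}. Altogether,
\begin{equation}\label{eq:rep}
\bigg\|\eta_*Y_T(z_*)-\frac{\beta_*\eta_*}2\int_0^T\omega_t'm_t''(\omega_t)\,\dd t-\eta_*\cM_{T\wedge\sigma}(z_*)\bigg\|_p\lesssim\nu_*^{-1/8}+\mathcal I_p,
\end{equation}
where $\mathcal I_p\coloneqq(\tau_T/T)^{1/2}\|d_0Y_0(\omega_0)\|_p$. The integral term in \eqref{eq:rep} is $O(1)$ by Lemma \ref{lem:char}. The martingale term has quadratic variation $O(1)$ by \eqref{eq:integrated}.

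\subsection{The initial condition}

In case (S), Theorem \ref{thm:EHR} gives $\mathcal I_p\prec\tau_T^{1/8}$, so $\mathcal I_p=o(1)$. In case (L) we cannot afford a factor $N^\eps$, and we use the following lemma.

\begin{lemma}\label{lem:global}
In case \textup{(L)} we have $\|Y_0(\omega_0)\|_p\le C_{p,T}$. Hence $\mathcal I_p\le C_{p,T}\,\tau_T^{1/2}$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $T$. Write $G=G_0(\omega_0)$ and $M=M_0(\omega_0)$, and let $\kappa_0$ be the normalized covariance of $H_0$. By Lemma \ref{lem:double}, $d_0\gtrsim\tau_0^2\ge T^2$. Thus $\|M'\|+\|M^{-1}\|\lesssim1$.

Let $x$ be a point of the base interval with $\dist(x,\supp\rho_0)\gtrsim1$. An eigenvalue at $x$ would give $\Im\Tr G_0(x+\ii N^{-2/3})\ge N^{2/3}$. Theorem \ref{thm:EHR} bounds this quantity by $O(N^{1/3})$, simultaneously for all such $x$. So $\|G\|\lesssim1$ except with probability $O(N^{-D})$, for any $D$. Since always $\|G\|\le N$, all moments of $\|G\|$ are bounded.

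Put $G^\circ\coloneqq G-\E G$. By Assumption \ref{as:cor}(i), the covariance operator of the Gaussian matrix $H_0$ has norm $O(1/N)$. The Gaussian Poincar\'e inequality in $L^p$ gives, for deterministic $X$,
\begin{equation}\label{eq:poinc}
\|\Tr XG^\circ\|_p\lesssim N^{-1/2}\big\|\,\|GXG\|_F\big\|_p\lesssim\|X\|_\hs .
\end{equation}
Taking $X=I$, we see that it remains to bound $\E Y_0(\omega_0)$.

Put $\Xi\coloneqq G-M$. Gaussian integration by parts gives $\E(H_0-A)G=-\E\,\cS_0[G]G$. Together with the MDE, this yields
\[
M^{-1}(\E\Xi)M^{-1}-\cS_0[\E\Xi]=\E\,\cS_0[\Xi]\,\Xi M^{-1}.
\]
Differentiating the MDE gives $M^{-1}M'M^{-1}-\cS_0[M']=I$. Multiply the previous display by $M'$, take the normalized trace, and use the symmetry of $\cS_0$. We obtain
\[
\langle\E\Xi\rangle=\E\big\langle M'\cS_0[G^\circ]\,G^\circ M^{-1}\big\rangle+\big\langle M'\cS_0[\E\Xi]\,(\E\Xi)M^{-1}\big\rangle .
\]
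By Theorem \ref{thm:EHR} and duality, $\|\E\Xi\|_\hs\prec1/N$. So the second term is $O_\prec(N^{-2})$.

For the first term, note that $\cS_0[G^\circ]_{xy}=N^{-1}\sum_{a,b}\kappa_0(xa,by)G^\circ_{ab}$. By \eqref{eq:poinc} and Assumption \ref{as:cor}(i),
\[
\E\|\cS_0[G^\circ]\|_\hs^2\lesssim N^{-4}\sum_{\alpha_1,\alpha_2}|\kappa_0(\alpha_1,\alpha_2)|^2\lesssim N^{-2}.
\]
As $\E\|G^\circ\|_\hs^2\lesssim1$, the first term is $O(1/N)$ by Cauchy--Schwarz. Hence $\E Y_0(\omega_0)=N\langle\E\Xi\rangle=O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}(a)]
In case (L), fix one allowed value of $T$. In both cases $\mathcal I_p\lesssim1$, so \eqref{eq:rep} and the Burkholder--Davis--Gundy inequality give $\|\eta_*Y_T(z_*)\|_p\lesssim1$. The field $Y^\theta$ has the law of $Y_T+N(m_T-m)$, and Lemma \ref{lem:transp} gives
\begin{equation}\label{eq:shift}
N\eta_*|m_T(z_*)-m(z_*)|\lesssim T .\qedhere
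\end{equation}
\end{proof}

\subsection{The limiting field}

\begin{proof}[Proof of Proposition \ref{prop:gauss}(b)]
Fix finitely many points $\zeta_j\in\HH$, and apply \eqref{eq:rep} at each $z_j\coloneqq E_0+\eta_0\zeta_j$, with its own stopping time. Put $\hat\tau\coloneqq\tau_T(E_0+\ii\eta_0)$ and $\hat\nu\coloneqq\nu_T(E_0+\ii\eta_0)$. These are comparable to $\tau_T(z_j)$ and $\nu_T(z_j)$. We have $\hat\nu\to\infty$, and $\hat\tau\lesssim\eta_0^{1/2}\to0$ by Lemmas \ref{lem:double} and \ref{lem:transp}. In both cases $T/\hat\tau\to\infty$. So the right side of \eqref{eq:rep} tends to zero, and with probability $1-o(1)$ all the stopping times are infinite. We compute the brackets on this event.

Let $z=E_0+\eta_0\zeta$ and $w=E_0+\eta_0\xi$ be among the $z_j$ and their conjugates. Put
\[
q(z,w)\coloneqq\frac{m_T(z)-m_T(w)}{z-w}.
\]
By Lemma \ref{lem:transp}, $m_T$ has the same profile as $m$. Therefore $\hat\tau q(z,w)\to\fq_0(\zeta,\xi)$ locally uniformly, where $\fq_0$ is the difference quotient of $\fm$. It equals $\fq$, except in the case where we redefined $\fq$, and there $\fq_0=0$.

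Fix $R>1$ and write $s=T-t$. By \eqref{eq:errors} and Cauchy--Schwarz, the times with $s\ge R\hat\tau$ contribute $O(R^{-1}+\hat\nu^{-3/8})$ to $\eta_0^2[\cM(z),\cM(w)]_T$. By Lemma \ref{lem:char}, they contribute $O(R^{-1/2})$ to the integral term in \eqref{eq:rep}.

For $s\le R\hat\tau$ we have $y_t\sim\eta_0$ and $|\omega_t'|\lesssim1$, with constants depending on $R$. By Lemma \ref{lem:char}, either $z=w$ or $|\omega_t(z)-\omega_t(w)|\gtrsim\eta_0$. Partial fractions and \eqref{eq:interp} thus give
\[
\big\langle G_t(\omega_t(z))^2G_t(\omega_t(w))^2\big\rangle=\int\frac{\rho_t(x)\,\dd x}{(x-\omega_t(z))^2(x-\omega_t(w))^2}+O\Big(\frac{\hat\nu^{13/16}}{N\eta_0^4}\Big).
\]
The error contributes $O(\hat\nu^{-3/16})$ to $\eta_0^2[\cM(z),\cM(w)]_T$. For the main term, subordination gives
\[
\int\frac{\rho_t(x)\,\dd x}{(x-\omega_t(z))(x-\omega_t(w))}=\frac q{1+sq}=\partial_s\log(1+sq),
\]
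and $|1+sq|\ge1/2$ by Lemma \ref{lem:char}. Apply $\partial_z\partial_w$, integrate over $0\le s\le R\hat\tau$, and compare with \eqref{eq:bracket}. The contribution of these times to the rescaled bracket converges to
\begin{equation}\label{eq:KR}
\frac2\beta\,\partial_\zeta\partial_\xi\log\big(1+R\,\fq_0(\zeta,\xi)\big).
\end{equation}
Likewise $\omega_t'm_t''(\omega_t)=\partial_z\partial_s\log(1+s\,m_T'(z))$. So their contribution to $\frac12\beta_*\eta_0\int\omega_t'm_t''(\omega_t)\,\dd t$ converges to
\begin{equation}\label{eq:BR}
\frac{\beta_*}2\,\frac{\dd}{\dd\zeta}\log\big(1+R\,\fm'(\zeta)\big).
\end{equation}

The bound $|1+R\fq_0|\ge1/2$ holds for all $\zeta,\xi$ and $R$. Thus each map $\zeta\mapsto\fm(\zeta)+\zeta/R$ is injective on $\HH$. By Hurwitz's theorem, $\fm$ is either injective or identically $\ii$ on $\HH$. Also $\fq_0\ne0$ when $\zeta$ and $\xi$ lie in opposite half-planes. Hence $\fq$ has no zeros. As $R\to\infty$, the expressions \eqref{eq:KR} and \eqref{eq:BR} converge to the covariance and the mean in \eqref{eq:field}. In the exceptional case $\fq_0=0$, both they and their claimed limits vanish.

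The rescaled stopped martingales are continuous. Their brackets are bounded by constants and converge in probability to deterministic limits. For any real linear combination $Z$ of their real and imaginary parts, $\E\exp(\ii Z_T+[Z]_T/2)=1$. It follows that they are asymptotically jointly Gaussian, and their moments converge because they are bounded in every $L^p$. By \eqref{eq:rep}, the joint moments of $\eta_0Y_T(z_j)$ and their conjugates converge to those of $\cY$.

By \eqref{eq:shift}, passing from $Y_T$ to $Y^\theta$ adds a deterministic shift of size $O(T)$. In case (S), $T\to0$. In case (L), neither $Y^\theta$ nor the limit $\cY$ depends on $T$, so we let $T\downarrow0$ after $N\to\infty$.
\end{proof}

\end{document}
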